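\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\F}{\mathrm{F}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\h}{\mathrm{h}}
\renewcommand{\t}{\mathrm{t}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\CycSyn}{\mathrm{CycSyn}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\Vect}{\mathrm{Vect}}
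\newcommand{\Proj}{\mathrm{Proj}}
\newcommand{\QRSP}{\mathrm{QRSP}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\cofib}{\mathrm{cofib}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

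\title{Cyclotomic realizations of prismatic $F$-gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that, over a quasisyntomic ring $R$ of any dimension, every vector bundle $F$-gauge with
Hodge--Tate weights in $[0,p-1]$ comes from a cyclotomic $\THH(R;\bZ_p)$-module, and that in weights
$[0,p-2]$ this module is unique once it is equipped with Adams operations. In particular, for odd
$p$, cyclotomic spectra classify $p$-divisible groups over $R$. We also address a question of Antieau
and Riggenbach: the Dieudonn\'e functor deforms to cyclotomic synthetic spectra, compatibly with base
change, modulo $\tau^{p-1}$ but not modulo $\tau^p$.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$ and a quasisyntomic ring $R$. Bhatt, Morrow, and Scholze~\cite{bms} extract the
prismatic and syntomic cohomology of $R$ from a motivic filtration on the cyclotomic spectrum
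$\THH(R)$. Both sides of this construction have a theory of coefficients. On the topological side
there are cyclotomic $\THH(R)$-modules. On the algebraic side there are prismatic $F$-gauges, which
are quasicoherent sheaves on the stack $R^{\Syn}$ of Drinfeld and Bhatt--Lurie~\cite{bhatt}.

Antieau and Riggenbach~\cite{ar} interpolate between the two. They make the motivic filtration into an
algebra in an $\infty$-category $\CycSyn$ of cyclotomic synthetic spectra. Modules over this algebra
depend on a deformation parameter $\tau$: inverting $\tau$ gives cyclotomic spectra, while killing
$\tau$ gives algebraic objects. When $R$ is smooth over a perfect field, they use Dieudonn\'e theory
to attach to each formal $p$-divisible group a module on which $\tau$ vanishes. The question which
motivated their work is whether this functor deforms to flat modules.

This paper studies which $F$-gauges deform, and how functorially. Call a cyclotomic $\THH(R)$-module
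\emph{flat} if it is built from finitely generated projective cells in finitely many even dimensions
and its linearized Frobenius is locally invertible (Definition~\ref{def:flat}). If the cells lie in
dimensions $0,2,\ldots,2w$, the module has \emph{weights in $[0,w]$}. Flat modules have canonical
synthetic lifts, and reduction modulo $\tau$ is a functor
\[\gr\colon\Flat(R)\to\Vect(R^{\Syn})\]
which takes weights to Hodge--Tate weights. The group $\mu_{p-1}\subseteq\bZ_p^\times$ acts on
$\THH(R)$ by Adams operations. We write $\Flat^\psi(R)$ for the $\infty$-category of flat modules with
a compatible action which is the standard one on $\gr$ (Definition~\ref{def:adams}).

\begin{introthm}\label{thm:A}
Let $R$ be a quasisyntomic ring and consider the functor
\[\gr\colon\Flat^\psi_{[0,w]}(R)\to\Vect_{[0,w]}(R^{\Syn}).\]
\begin{enumerate}
\item[{\em (a)}] If $w\leq p-1$, it is essentially surjective.
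\item[{\em (b)}] If $w\leq p-2$, it is full and is a bijection on equivalence classes of objects.
\item[{\em (c)}] If $w\leq p-3$, it is an equivalence on homotopy categories, and the mapping spaces
of the source have $\pi_i=0$ for $0<i<p-w-2$.
\end{enumerate}
\end{introthm}

Theorem~\ref{thm:A} is an algebraicity theorem in the tradition of Bousfield~\cite{bousfield},
Franke~\cite{franke}, and Patchkoria--Pstr\k{a}gowski~\cite{pp}, and the idea of playing sparseness
against a vanishing range is theirs. Their results require $p$ to be large compared with a
cohomological dimension. Here there is no condition on the dimension of $R$. The range $[0,p-2]$ in
(b) is the one in which Terentiuk, Vologodsky, and Xu~\cite{tvx} compare $F$-gauges with
Fontaine--Laffaille modules, and the bounds in (c) are optimal (Example~\ref{ex:optimal}).

Combining Theorem~\ref{thm:A} with prismatic Dieudonn\'e theory~\cite{alb,mondal} gives a topological
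classification of the category $\BT(R)$ of $p$-divisible groups.

\begin{introcor}\label{cor:B}
Let $R$ be a quasisyntomic ring. For every $p$, the Dieudonn\'e $F$-gauge of any $p$-divisible group
over $R$ lifts to a flat cyclotomic $\THH(R)$-module. If $p\geq 3$, isomorphism classes of
$p$-divisible groups correspond bijectively to equivalence classes in $\Flat^\psi_{[0,1]}(R)$. If
$p\geq 5$, there is an equivalence
\[\BT(R)^{\op}\simeq\h\,\Flat^\psi_{[0,1]}(R),\]
natural in $R$.
\end{introcor}

Over a perfect field, the work of Antieau and Nikolaus~\cite{an} realizes $V$-complete Dieudonn\'e
modules in the heart of the cyclotomic $t$-structure. Earlier, Kaledin~\cite{kaledin} had compared
cyclotomic complexes of abelian groups with filtered Dieudonn\'e modules.

For $p\geq5$, the corollary gives a positive answer to the question of~\cite{ar} on homotopy
categories. It is natural to expect that the resulting functor lifts to one of $\infty$-categories.
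Our second theorem shows that it has no such lift which is compatible with base change, and finds the
order at which the deformation stops.

\begin{introthm}\label{thm:C}
Let $k$ be a perfect field of characteristic $p$.
\begin{enumerate}
\item[{\em (a)}] The Dieudonn\'e functor deforms to flat modules modulo $\tau^{p-1}$, naturally in the
quasisyntomic ring $R$.
\item[{\em (b)}] It has no deformation modulo $\tau^p$ which is natural in smooth $k$-algebras. Its
restriction to formal $p$-divisible groups has no such deformation modulo $\tau^{p^2}$.
\item[{\em (c)}] If $p$ is not nilpotent in $R$, then the Dieudonn\'e functor over the single ring
$R$ does not lift to $\Flat(R)$, even on formal $p$-divisible groups.
\end{enumerate}
\end{introthm}

The obstruction in (b) is elementary. A natural deformation modulo $\tau^n$ would produce a logarithm,
to order $n$, for the formal group of an elliptic curve in characteristic $p$. The proof passes
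through the bar construction of the curve. It was suggested by the use of classifying stacks by
Antieau, Bhatt, and Mathew~\cite{abm} to find differentials in the HKR spectral sequence.

Two points are not settled here. We do not know whether the bound in Theorem~\ref{thm:A}(a) is
optimal. Nor do we settle the following version of the question of~\cite{ar}, in which one asks for
full coherence but gives up base change.

\begin{question}
If $A$ is a fixed smooth $k$-algebra, does the Dieudonn\'e functor over $A$ lift to a functor of
$\infty$-categories with values in $\Flat(A)$?
\end{question}

\subsection{Conventions}

Quasisyntomic rings are $p$-complete, as in~\cite{bms}. Cyclotomic spectra are $p$-typical and are
understood as in~\cite{ns}. We $p$-complete $\THH$, its variants, and tensor products without comment.
We write $\QRSP_R$ for the category of quasiregular semiperfectoid (qrsp) $R$-algebras, of cardinality
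below a suitable bound, and we put
\[\RG(R,F)=\lim_{S\in\QRSP_R}F(S)\]
for a functor $F$ on $\QRSP_R$. If $F$ is a quasisyntomic sheaf, this is its unfolding in the sense
of~\cite[Prop.~4.31]{bms}.

\section{Flat cyclotomic modules}

In this section, we introduce a tower of $\infty$-categories $\cV_n(R)$, defined using only even ring
spectra. We identify its first term with vector bundles on $R^{\Syn}$ and its limit with flat
cyclotomic modules.

\subsection{Even projective modules}

\begin{recollection}\label{rec}
Let $S$ be qrsp. We use the following results.
\begin{enumerate}
\item[(a)] The rings $\THH(S)$, $\THH(S)^{\t C_p}$, $\TC^-(S)$, and $\TP(S)$ are even. Write
\[\cA=\cA(S)=\pi_{2*}\TC^-(S),\qquad\cB=\cB(S)=\pi_{2*}\TP(S),\]
with $\pi_{2j}$ in degree $j$. We have $\pi_{2*}\THH(S)=\cA/J$, where $J$ is generated by a
nonzerodivisor $t$ of degree $-1$, and $\cA$ is $J$-adically complete in each degree. The map $\can$
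identifies $\cB$ with $\cA[1/t]$. The Frobenius $\varphi\colon\cA\to\cB$ satisfies
$\varphi(J)\cB=I\cB$ for an invertible ideal $I\subseteq\cA_0=\cB_0$, and
$\pi_{2*}\THH(S)^{\t C_p}=\cB/I\cB$. See~\cite[Secs.~6, 7]{bms}.
\item[(b)] The group $\cA_j$ is the Nygaard completion of $\mathrm{N}^{\geq j}\Delta_S\{j\}$, where
$\Delta_S$ is the initial prism of $S$. This identification is compatible with Frobenius and with $I$;
see~\cite[Thm.~13.1]{bs} and~\cite[Sec.~6.2]{bl}. In particular $\varphi(I)\subseteq(p,I)$, and each
$\cA_j$ is derived $(p,I)$-complete.
\item[(c)] If $R$ is quasisyntomic, then $\RG(R,\THH)\simeq\THH(R)$ and $\RG(R,\pi_0\THH)\simeq R$
by~\cite{bms}. Moreover $\RG(R,\pi_{2j}\THH)$ lies in $\D^{\leq j}(R)$; see~\cite[Sec.~5]{ammn}
or~\cite[Rem.~5.5.8]{bl}.
\end{enumerate}
\end{recollection}

\begin{definition}
If $E$ is an even $\mathbf{E}_\infty$-ring, let $\Proj(E)$ be the $\infty$-category of retracts of
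finite sums of even shifts of $E$. Its mapping spectra are even, and its homotopy category is the
category of finitely generated projective graded $\pi_{2*}E$-modules. For $n\geq1$, let $\Proj_n(E)$
be obtained by applying $\tau_{\leq 2n-2}$ to mapping spaces, and put $\Proj_\infty(E)=\Proj(E)$.
For $R$ quasisyntomic and $1\leq n\leq\infty$, let
\[\cV_n(R)=\lim_{S\in\QRSP_R}\mathrm{Eq}\bigl(\varphi^*,\can^*\colon
\Proj_n(\TC^-(S))\rightrightarrows\Proj_n(\TP(S))\bigr).\]
\end{definition}

Thus an object of $\cV_n(R)$ is a compatible system of modules $N(S)$ together with equivalences
$\varphi^*N(S)\simeq\can^*N(S)$. These $\infty$-categories are additive and symmetric monoidal, all
their objects are dualizable, and $\cV_\infty(R)=\lim_n\cV_n(R)$. The functors
$\gr\colon\cV_n(R)\to\cV_1(R)$ are conservative. We write $\cO\{j\}\in\cV_1(R)$ for the object given by
the homotopy groups of $\TC^-(S)[-2j]$.

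\begin{definition}[Weights]
Let $\overline N$ be a system of finitely generated projective graded $\pi_{2*}\THH(S)$-modules, for
$S\in\QRSP_R$, which is compatible with base change. By $p$-completely faithfully flat descent, the
modules $\overline N(S)\otimes_{\pi_{2*}\THH(S)}S$ come from a finitely generated projective graded
$R$-module $\bigoplus_bP_b$. The \emph{weights} of $\overline N$ are the integers $b$ with $P_b\neq0$.
The weights of a compatible system $N$ of projective graded $\cA$-modules, or of an object of
$\cV_n(R)$, are those of $N/JN$. For example, $\cO\{-1\}$ has weight $1$.
\end{definition}

\begin{lemma}\label{lem:nygaard}
If the weights of $\overline N$ are at least $a$, then $\RG(R,\overline N_j)$ lies in
$\D^{\leq j-a}(R)$. It vanishes for $j<a$ and equals $P_a$ for $j=a$.
\end{lemma}

\begin{proof}
Filter $\overline N(S)$ by the submodules generated in degrees at most $b$. This filtration is finite
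and functorial in $S$. In degree $j$ its graded pieces are $P_b\otimes_R\pi_{2j-2b}\THH(S)$ for
$b\geq a$. Now apply Recollection~\ref{rec}(c).
\end{proof}

\subsection{Comparison to $F$-gauges}

The definition of $\cV_1(R)$ involves Nygaard-complete prismatic cohomology, while that of $R^{\Syn}$
does not. The Frobenius removes the difference, by the argument which Bhatt and Lurie use
in~\cite[Sec.~7.4]{bl} for syntomic cohomology.

\begin{proposition}\label{prop:gauges}
Nygaard completion is an equivalence $\Vect(R^{\Syn})\simeq\cV_1(R)$.
\end{proposition}

\begin{proof}
By quasisyntomic descent, we may assume that $R=S$ is qrsp. Put
\[\cA'=\bigoplus_j\mathrm{N}^{\geq j}\Delta_S\{j\},\qquad\cB'=\bigoplus_j\Delta_S\{j\}=\cA'[1/t].\]
Then $\Vect(S^{\Syn})$ is the category of finitely generated projective graded $\cA'$-modules $N'$
with an isomorphism $\varphi^*N'\cong N'[1/t]$ of graded $\cB'$-modules;
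see~\cite[Secs.~5.5, 6.1]{bhatt}.

The Frobenius carries $\mathrm{N}^{\geq j+m}\Delta_S\{j\}$ into $I^m\Delta_S\{j\}$, and $\Delta_S$ is
$I$-adically complete. Hence $\varphi\colon\cA'\to\cB'$ extends to a map
$\widetilde\varphi\colon\cA\to\cB'$. By continuity, its composite with $\cB'\to\cB$ is $\varphi$.

The map $\cA'\to\cA$ is an isomorphism modulo all powers of $t$, which is a nonzerodivisor in both
rings. By Beauville--Laszlo gluing~\cite[Tag 0BNI]{stacks}, giving $N'$ is the same as giving finitely
generated projective graded modules $N$ over $\cA$ and $L$ over $\cB'$, together with an isomorphism
$L\otimes_{\cB'}\cB\cong N[1/t]$. A Frobenius structure on $N'$ is then an isomorphism
$\widetilde\varphi^*N\cong L$. We may use it to eliminate $L$. What remains is $N$ together with an
isomorphism $\varphi^*N\cong N[1/t]$, which is an object of $\cV_1(S)$.
\end{proof}

Under this equivalence, weights are Hodge--Tate weights. From now on we identify the two categories.

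\subsection{Comparison to cyclotomic spectra}

If $M$ is a $\THH(R)$-module and $S$ is an $R$-algebra, put $M_S=M\otimes_{\THH(R)}\THH(S)$.

\begin{definition}[Flat modules]\label{def:flat}
A $p$-complete $\THH(R)$-module $M$ in cyclotomic spectra is \emph{flat} if
\begin{enumerate}
\item[(i)] $M$ is bounded below and $M\otimes_{\THH(R)}R$ is a finite sum $\bigoplus_bP_b[2b]$, where
the $P_b$ are finitely generated projective $R$-modules;
\item[(ii)] for every $S\in\QRSP_R$, the linearized Frobenius
\[M_S\otimes_{\THH(S),\varphi}\THH(S)^{\t C_p}\to M_S^{\t C_p}\]
is an equivalence.
\end{enumerate}
We write $\Flat(R)$ for the $\infty$-category of flat modules.
\end{definition}

\begin{proposition}\label{prop:flat}
The functor $M\mapsto(M_S^{\h S^1})_S$ is an equivalence $\Flat(R)\simeq\cV_\infty(R)$.
\end{proposition}

\begin{proof}
Condition (i) says that $M$ is a finite iterated extension of even shifts of finitely generated
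projective $\THH(R)$-modules.

Suppose first that $R=S$ is qrsp. By evenness these extensions split, so (i) says that the underlying
module lies in $\Proj(\THH(S))$. If such an $M$ has an $S^1$-action, then $N=M^{\h S^1}$ is even and
$t$-complete, with $N/t\simeq M$. Lifting projective generators shows that $N$ lies in
$\Proj(\TC^-(S))$. It follows that $M\mapsto M^{\h S^1}$ is inverse to
$N\mapsto N\otimes_{\TC^-(S)}\THH(S)$.

Since $N$ is a retract of a finite sum of shifts of $\TC^-(S)$, we have
\[M^{\t C_p}\simeq\can^*N\otimes_{\TP(S)}\THH(S)^{\t C_p},\qquad(M^{\t C_p})^{\h S^1}\simeq\can^*N.\]
A Frobenius on $M$ is therefore the same thing as a $\TP(S)$-linear map $\varphi^*N\to\can^*N$.
Condition (ii) says that this map is an equivalence modulo $I$. As $I$ lies in the Jacobson radical,
this happens exactly when the map is an equivalence. This proves the proposition for $S$.

It remains to show that $\Flat(R)\simeq\lim_S\Flat(S)$. We begin with underlying modules. If $M$
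satisfies (i), then $M\simeq\RG(R,M_S)$ by Recollection~\ref{rec}(c). Conversely, let
$M_S\in\Proj(\THH(S))$ be a compatible system with lowest weight $a$. Put
\[M=\RG(R,M_S),\qquad\F^{\geq j}M=\RG(R,\tau_{\geq2j}M_S).\]
This filtration is complete. By Lemma~\ref{lem:nygaard}, $\gr^jM$ is $(j+a)$-connective, and hence so
is $\F^{\geq j}M$. Thus $M$ is $2a$-connective with $\pi_{2a}M=P_a$. Choose a finitely generated
projective $\THH(R)$-module $\widetilde P$ and a map $\widetilde P[2a]\to M$ which is an isomorphism
on $\pi_{2a}$. The maps $\widetilde P_S[2a]\to M_S$ are split injective, and their cofibers form a
compatible system with fewer weights. By induction, $M$ satisfies (i) and its base changes are the
given $M_S$. We obtain an equivalence on underlying modules, and so also on modules with $S^1$-action.

To descend the Frobenius, it suffices to show that $M^{\t C_p}\simeq\RG(R,M_S^{\t C_p})$. Fixed points
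commute with limits, so we must show that
\[M_{\h C_p}\to\RG(R,(M_S)_{\h C_p})\]
is an equivalence. The Whitehead towers of the $M_S$ induce complete filtrations on both sides; on the
left this uses the connectivity of $\F^{\geq j}M$. We may therefore replace $M_S$ by
$X_S=\pi_{2j}M_S$. The $C_p$-action on this diagram is trivial because it extends to $S^1$. For a
bounded below complex $X$ with trivial action, we have
\[X_{\h C_p}\simeq\prod_{i\geq0}X\otimes^{\mathrm{L}}_{\bZ}\H_i(C_p,\bZ)[i].\]
This formula applies to each $X_S$ and, by Lemma~\ref{lem:nygaard}, to $\RG(R,X_S)$. Its right-hand
side commutes with limits, which completes the proof.
\end{proof}

\begin{remark}[Synthetic lifts]\label{rem:synthetic}
For $S$ qrsp, $T=\tau_{\geq2\star}\THH(S)$ is an $\mathbf{E}_\infty$-algebra in $\CycSyn$.
By~\cite[Secs.~3.2, 3.3]{ar}, its synthetic fixed points and Tate constructions are the double-speed
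Whitehead towers of the usual ones. The first half of the proof above can thus be repeated with
filtrations. It turns $N\in\cV_\infty(S)$ into the $T$-module
\[\tau_{\geq2\star}N\otimes_{\tau_{\geq2\star}\TC^-(S)}T\]
in $\CycSyn$, whose underlying filtered module is a retract of a finite sum of twists $T(b)[2b]$.
Unfolding gives a module over the motivic filtration on $\THH(R)$. Reduction modulo $\tau^n$ truncates
mapping spaces to $\tau_{\leq2n-2}$. This is why we call $\cV_n(R)$ the $\infty$-category of
\emph{flat modules modulo $\tau^n$}.

For $R$ smooth over a perfect field, the functor of~\cite{ar} takes values in modules over the de
Rham--Witt complex, which is the reduction modulo $\tau$ of the motivic filtration on
$\mathrm{TR}(R)$. Accordingly, we read their question as asking for a lift of the Dieudonn\'e
$F$-gauge along $\cV_\infty(R)\to\cV_1(R)$.
\end{remark}

\section{Realizing $F$-gauges}

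The obstructions to lifting through the tower $\cV_n(R)$ lie in syntomic cohomology with
coefficients. We first bound this cohomology independently of the dimension of $R$. We then use Adams
operations to remove the first $p-2$ layers of the tower.

\subsection{Syntomic cohomology with coefficients}

Let $M\in\cV_1(R)$ have underlying system of graded $\cA$-modules $N$, and put $L=\can^*N=N[1/t]$. The
Frobenius structure gives a $\varphi$-semilinear map $\varphi_M\colon N\to L$. Define
\[\RG(R,M\{j\})=\RG\bigl(R,\fib(\can-\varphi_M\colon N_j\to L_j)\bigr).\]
For $M=\cO$, this is $\bZ_p(j)(R)$.

\begin{proposition}\label{prop:bound}
If the weights of $M$ are at least $a$, then $\RG(R,M\{j\})$ lies in $\D^{\leq j-a+1}(\bZ_p)$.
\end{proposition}

\begin{proof}
Consider the invertible $\cA_0$-modules
\[I_m=I\otimes\varphi^*I\otimes\cdots\otimes(\varphi^{m-1})^*I,\qquad I_0=\cA_0.\]
They form a tower, using the maps $(\varphi^m)^*I\to\cA_0$, and $I_{m+1}=I\otimes\varphi^*I_m$. Since
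$\varphi_M(JN)\subseteq IL$, we have maps of towers
\[\can\colon I_m\otimes(JN)_j\to I_m\otimes L_j,\qquad
\varphi_M\colon I_m\otimes(JN)_j\to I_{m+1}\otimes L_j\to I_m\otimes L_j.\]
Let $K_m$ be the fiber of their difference. The transition maps of these towers are multiplication by
elements of $(p,I)$, and their terms are derived $(p,I)$-complete. Hence $\lim_mK_m\simeq0$.

The map $\varphi_M$ shifts the tower by one step, so it is null on graded pieces. The map $\can$ is
injective with cokernel $I_m\otimes C$, where $C=L_j/(JN)_j$. Thus, functorially in $S$,
\[\cofib(K_{m+1}\to K_m)\simeq\cofib(I_{m+1}\otimes C\to I_m\otimes C)[-1].\]
The group $I_m\otimes C$ has a finite filtration with graded pieces
\[(I_m\otimes J^{-i}N/J^{1-i}N)_j,\qquad0\leq i\leq j-a.\]
The system $I_m\otimes J^{-i}N$ has weights at least $a+i$. By Lemma~\ref{lem:nygaard}, it follows
that $\RG(R,I_m\otimes C)$ lies in $\D^{\leq j-a}$. Therefore the graded pieces of the tower
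$\RG(R,K_m)$ lie in $\D^{\leq j-a+1}$.

Consequently $\RG(R,K_0)$ is the limit of a tower in $\D^{\leq j-a+1}$ whose transition maps are
surjective on $\H^{j-a+1}$. Such a limit again lies in $\D^{\leq j-a+1}$. Finally, the cofiber of
$\RG(R,K_0)\to\RG(R,M\{j\})$ is $\RG(R,(N/JN)_j)$, which lies in $\D^{\leq j-a}$.
\end{proof}

\begin{remark}[History]
For $M=\cO$, the proposition is part of~\cite[Thm.~5.1]{ammn}. Antieau and Riggenbach~\cite{ar} give
another proof in that case using a synthetic version of $\mathrm{TR}$. The tower $K_m$ is an algebraic
form of their argument.
\end{remark}

\subsection{Adams operations}

The group $\bZ_p^\times$ acts on the $p$-completed circle. By~\cite[Sec.~9.4]{bms}, this induces an
action on the diagram of $\mathbf{E}_\infty$-rings
\[\can,\varphi\colon\TC^-(S)\rightrightarrows\TP(S),\]
natural in $S$, under which $\gamma$ acts on $\pi_{2j}$ as multiplication by $\gamma^j$. Let
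$\mu=\mu_{p-1}\subseteq\bZ_p^\times$. It acts on each $\cV_n(R)$.

\begin{definition}\label{def:adams}
Let $\cV_n^\psi(R)\subseteq\cV_n(R)^{\h\mu}$ be the full subcategory of objects for which each
$\gamma\in\mu$ acts on each $\pi_{2j}N(S)$ as multiplication by $\gamma^j$. Let
$\Flat^\psi(R)=\cV_\infty^\psi(R)$.
\end{definition}

The formula $\gamma^j$ defines a semilinear action on every graded module, and this action commutes
with all graded maps. Hence $\cV_1^\psi(R)=\cV_1(R)$.

\begin{lemma}\label{lem:obstruction}
For $M,M'\in\cV_1(R)$ and $n\geq0$, put
\[H_n(M,M')=\begin{cases}\RG(R,(M^\vee\otimes M')\{n\})&\text{if $p-1$ divides $n$,}\\
0&\text{otherwise.}\end{cases}\]
Let $n\geq1$.
\begin{enumerate}
\item[{\em (a)}] Given lifts of $M$ and $M'$ to $\cV_{n+1}^\psi(R)$, the mapping spaces in
$\cV_m^\psi(R)$, for $m\leq n+1$, are the infinite loop spaces of spectra $\map_m$. We have
$\map_1\simeq H_0(M,M')$ and a fiber sequence
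\[H_n(M,M')[2n]\to\map_{n+1}\to\map_n.\]
\item[{\em (b)}] A lift of $M$ to $\cV_n^\psi(R)$ lifts further to $\cV_{n+1}^\psi(R)$ if a certain
class in $\H^{2n+2}(H_n(M,M))$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cK=\QRSP_R\times\mathrm{B}\mu\times(\bullet\rightrightarrows\bullet)$. The rings $\TC^-(S)$ and
$\TP(S)$ form a $\cK$-diagram $E$ of even $\mathbf{E}_\infty$-rings, and
\[\cV_n(R)^{\h\mu}=\lim_{\cK}\Proj_n(E).\]
The degree $n$ homomorphisms between the graded modules underlying $M$ and $M'$ form a $\cK$-diagram
$\mathrm{Hom}_n$ of abelian groups. Its derived limit is $\RG(R,(M^\vee\otimes M')\{n\})^{\h\mu}$,
where $\gamma$ acts by $\gamma^n$. The order of $\mu$ is prime to $p$, so this limit is $H_n(M,M')$.

For (a), let $\map_m$ be the limit over $\cK$ of the connective mapping spectra in the additive
$\infty$-categories $\Proj_m(E)$. Passing from $m=n+1$ to $m=n$ removes the single homotopy group
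$\mathrm{Hom}_n$ in degree $2n$. This gives the fiber sequence.

For (b), the fibers of $\Proj_{n+1}(E)^\simeq\to\Proj_n(E)^\simeq$ over the given lift form a
$\cK$-diagram of Eilenberg--Mac Lane spaces of type $K(\mathrm{Hom}_n,2n+1)$. This is a gerbe in the
$\infty$-topos of $\cK$-diagrams of spaces. By~\cite[Sec.~7.2.2]{htt}, it has a global section exactly
when its class in $\H^{2n+2}(\cK,\mathrm{Hom}_n)$ vanishes. A global section is the required lift.
\end{proof}

\subsection{The realization theorem}

Theorem~\ref{thm:A} is a special case of the following statement, in view of
Propositions~\ref{prop:gauges} and~\ref{prop:flat}.

\begin{theorem}\label{thm:realization}
Let $M,M'\in\cV_1(R)$ have weights in a common interval $[a,a+w]$.
\begin{enumerate}
\item[{\em (a)}] If $w\leq p-1$, then $M$ lifts to $\cV_\infty^\psi(R)$.
\item[{\em (b)}] Let $\widetilde M$ and $\widetilde M'$ be lifts of $M$ and $M'$ to
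$\cV_\infty^\psi(R)$. The map
\[\Map(\widetilde M,\widetilde M')\to\mathrm{Hom}(M,M')\]
is surjective on $\pi_0$ if $w\leq p-2$ and bijective on $\pi_0$ if $w\leq p-3$. The homotopy groups
$\pi_i$ of its source vanish for $0<i<p-w-2$.
\item[{\em (c)}] If $w\leq p-2$, then any two lifts of $M$ to $\cV_\infty^\psi(R)$ are equivalent.
\end{enumerate}
\end{theorem}

\begin{proof}
The weights of $M^\vee\otimes M'$ are at least $-w$. By Proposition~\ref{prop:bound}, the complex
$H_n(M,M')$ lies in $\D^{\leq n+w+1}$. It vanishes for $0<n<p-1$.

Suppose that $w\leq p-1$ and $n\geq p-1$. Then $2n+2>n+w+1$. So every obstruction group in
Lemma~\ref{lem:obstruction}(b) vanishes. A compatible sequence of lifts is an object of the limit
$\cV_\infty^\psi(R)$, which proves (a).

The spectrum $H_n(M,M')[2n]$ is $(n-w-1)$-connective. By Lemma~\ref{lem:obstruction}(a), the fiber of
$\lim_n\map_n\to\map_1$ has a complete filtration with these graded pieces, for $n\geq p-1$. Their
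connectivities tend to infinity, so the fiber is $(p-w-2)$-connective. The spectrum $\map_1$ is
coconnective with $\pi_0=\mathrm{Hom}(M,M')$. Part (b) follows from the long exact sequence.

For (c), use (b) to lift the identity of $M$. The lift is an equivalence because $\gr$ is conservative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The prismatic Dieudonn\'e theory of Ansch\"utz and Le Bras~\cite{alb}, in the form given by
Mondal~\cite{mondal}, is an equivalence
\[\BT(R)^{\op}\simeq\Vect_{[0,1]}(R^{\Syn})\]
which is natural in the quasisyntomic ring $R$. Apply Theorem~\ref{thm:A} with $w=1$.
\end{proof}

\begin{example}[Optimality]\label{ex:optimal}
Let $0\leq w\leq p-2$, let $m=w+p-1$, and let $R=\bF_p[x_1^{\pm1},\ldots,x_m^{\pm1}]$. Cup product with
the symbol $\{x_1,\ldots,x_m\}$ makes $\bZ_p(0)(\bF_p)[-m]$ a summand of $\bZ_p(m)(R)$, with retraction
given by iterated residues. Thus $\H^{m+1}(\bZ_p(m)(R))\neq0$.

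Take $M=\cO\{-w\}$ and $M'=\cO$, so that $H_{p-1}(M,M')=\bZ_p(m)(R)$. In the proof of
Theorem~\ref{thm:realization}, this layer contributes a nonzero group in degree $p-w-2$, and all later
layers are more connective. So the vanishing range in Theorem~\ref{thm:A}(c) cannot be improved, and
for $w=p-2$ the functor $\gr$ is not faithful on homotopy categories.
\end{example}

\section{Deformations of the Dieudonn\'e functor}

This section is devoted to the proof of Theorem~\ref{thm:C}. Since the objects of $\cV_n(R)$ are
dualizable, we may replace the Dieudonn\'e functor by its dual. This is an equivalence
\[\DD\colon\BT(R)\simeq\Vect_{[-1,0]}(R^{\Syn})\]
with $\DD(\mu_{p^\infty})=\cO\{1\}$.

\subsection{Deformations of finite order}

\begin{definition}
Let $1\leq n\leq\infty$. A \emph{deformation of order $n$} over $R$ is a functor
$\bD\colon\BT(R)\to\cV_n(R)$ together with an isomorphism $\gr\circ\bD\cong\DD$. A \emph{natural}
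deformation on a category of quasisyntomic rings is a natural transformation $\BT(-)\to\cV_n(-)$, of
functors valued in $\infty$-categories, which lifts $\DD$. We use the same terms for the restriction
to formal $p$-divisible groups.
\end{definition}

\begin{proposition}\label{prop:order}
The functor $\gr\colon\cV_{p-1}(R)\to\cV_1(R)$ has a symmetric monoidal section which is natural in
$R$. In particular, there is a natural deformation of order $p-1$.
\end{proposition}

\begin{proof}
The complexes $H_n(M,M')$ vanish for $0<n<p-1$. By Lemma~\ref{lem:obstruction}, the symmetric monoidal
functor $\cV_{p-1}^\psi(R)\to\cV_1(R)$ is an equivalence. Compose its inverse with the forgetful
functor to $\cV_{p-1}(R)$.
\end{proof}

\begin{proposition}\label{prop:mixed}
If $p$ is not nilpotent in $R$, there is no deformation of order $\infty$ over $R$, even on the full
subcategory of finite sums of copies of $\mu_{p^\infty}$.
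\end{proposition}

\begin{proof}
The Banach algebra $R[1/p]$ is nonzero. So there is a map $R\to\cO_C$, where $C$ is a complete
algebraically closed extension of $\mathbf{Q}_p$.

A deformation preserves finite direct sums, because $\gr$ preserves them and is conservative. It
therefore gives an additive functor to $\Proj(\TC^-(\cO_C))$ which takes $\mu_{p^\infty}$ to
$\TC^-(\cO_C)[-2]$. Taking endomorphisms yields a map of $\mathbf{E}_1$-rings $\bZ\to\TC^-(\cO_C)$.
Equivalently, we obtain an $S^1$-equivariant map $\bZ\to\THH(\cO_C)$, and hence a ring map
\[\bZ^{\t C_p}\to\THH(\cO_C)^{\t C_p}.\]
This is impossible: $p=0$ in the source, while $\pi_0$ of the target is isomorphic to $\cO_C$
by~\cite[Sec.~6]{bms}.
\end{proof}

\subsection{Logarithms}

Fix a perfect field $k$ of characteristic $p$ and an elliptic curve $E$ over $k$ whose formal group has
height $h\in\{1,2\}$. Let $\fm\subseteq\cO_{E,0}$ be the maximal ideal and let $\omega=\fm/\fm^2$.

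If $\Lambda$ is a lattice, meaning a finitely generated free abelian group, let
$X_\Lambda=\mathrm{Hom}(\Lambda,E)$. This is an abelian variety which depends contravariantly on
$\Lambda$. Put
\[\Omega_\Lambda=k\otimes^{\mathrm{L}}_{\cO_{X_\Lambda,0}}k.\]
This is covariant in $\Lambda$, and $\pi_1\Omega_\Lambda=\Lambda\otimes\omega$.

\begin{lemma}\label{lem:log}
If $n\geq p^h$, there is no natural transformation
\[(\Lambda\otimes\omega)[1]\to\tau_{[1,n]}\Omega_\Lambda\]
of functors from lattices to $\D(k)$ which is an isomorphism on $\pi_1$.
\end{lemma}

\begin{proof}
Consider the cosimplicial lattice $\Lambda^m=\ker(\bZ^{m+1}\to\bZ)$, where $\bZ^{m+1}$ is free on the
set $[m]$ and the map is the sum. The cosimplicial group $\bZ^{\bullet+1}$ is acyclic, so
$\Tot\,\Lambda^\bullet\simeq\bZ[-1]$.

We have $X_{\Lambda^m}=E^{m+1}/E$. Hence there is an equivalence of derived fiber products
\[0\times_{X_{\Lambda^m}}0\simeq0\times_{E^{m+1}}E,\]
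and the right-hand side is the $(m+1)$-fold fiber product of $0$ over $E$. Thus
$\Omega_{\Lambda^\bullet}$ is the derived Amitsur complex of $\cO_{E,0}\to k$. Under this
identification, multiplication by $p$ on $\Lambda^\bullet$ is compatible with $[p]^*$ on $\cO_{E,0}$.

Choose a generator $z$ of $\fm$. The Amitsur complex is then also that of $k[z]\to k$, so it acquires a
grading. Its homotopy group $\pi_j$ is concentrated in grading $j$, and its totalization in grading $j$
is $k\cdot z^j$. It follows that the augmentation induces an equivalence
$\cO_{E,0}/\fm^{n+1}\simeq\Tot\,\tau_{\leq n}\Omega_{\Lambda^\bullet}$. Therefore
\[\Tot\,\tau_{[1,n]}\Omega_{\Lambda^\bullet}\simeq\fm/\fm^{n+1},\]
compatibly with $[p]^*$ and with the projection to the case $n=1$.

Evaluate a natural transformation as in the statement on $\Lambda^\bullet$ and totalize. We obtain a
map $\omega\to\fm/\fm^{n+1}$ which is an isomorphism modulo $\fm^2$, and which intertwines
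multiplication by $p$ with $[p]^*$. So there is a local parameter $f$ with
\[[p]^*f\equiv pf=0\pmod{\fm^{n+1}}.\]
But $[p]^*f$ vanishes to order exactly $p^h\leq n$, a contradiction.
\end{proof}

To obtain such a transformation from a deformation, we apply the deformation to a family of extensions
over the $X_\Lambda$.

\begin{construction}[The tautological extension]\label{const:ext}
Let $f\colon X_\Lambda\to\mathrm{Spec}\,k$ be the structure map, and let $\cH_\Lambda=\mathrm{R}f_*\cO$
be the cohomology of $X_\Lambda$ as a perfect complex on $k^{\Syn}$. Its underlying graded module over
\[\cA(k)=W(k)[\sigma,t]/(\sigma t-p)\]
is Nygaard-filtered crystalline cohomology. Its derived reduction modulo $(\sigma,t)$ is
$\RG(X_\Lambda,\Omega^j)[-j]$ in degree $j$; see~\cite[Secs.~3.3, 4.2]{bhatt}.

The total Hodge cohomology of an abelian variety has the same dimension as its rational crystalline
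cohomology. So a minimal free resolution of this graded module has zero differential, as
in~\cite[Sec.~3.5]{bhatt}. Hence the cohomology sheaves of $\cH_\Lambda$ are vector bundles, and their
reductions are the Hodge cohomology groups. In particular,
\[M_\Lambda=\H^1(\cH_\Lambda)\{1\}\]
has weights in $[-1,0]$, and its weight $0$ piece is $\H^0(X_\Lambda,\Omega^1)=\Lambda\otimes\omega$.

The origin splits $\H^0$ off from $\cH_\Lambda$. Truncation therefore gives a map
$M_\Lambda[-1]\to\cH_\Lambda\{1\}$ which is natural in $\Lambda$. Its adjoint
$f^*M_\Lambda\to\cO\{1\}[1]$ classifies an extension
\begin{equation}\label{eq:ext}
0\to\cO\{1\}\to\cE_\Lambda\to f^*M_\Lambda\to0
\end{equation}
of vector bundles on $X_\Lambda^{\Syn}$, again natural in $\Lambda$.

All three terms of~\eqref{eq:ext} have weights in $[-1,0]$, so they come from $p$-divisible groups. At
every geometric point, the Newton slopes of these groups are among those of $\mu_{p^\infty}$ and of
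$E[p^\infty]$. If $E$ is supersingular, the groups therefore have no \'etale part and are formal.
\end{construction}

\begin{theorem}\label{thm:nogo}
On the category of smooth $k$-algebras, there is no natural deformation of order $p$, and there is no
natural deformation of order $p^2$ for formal $p$-divisible groups.
\end{theorem}

\begin{proof}
Take $E$ to be ordinary in the first case and supersingular in the second. Both kinds of curve exist
over $\bF_p$. Put $n=p^h$ and suppose that $\bD$ is a natural deformation of order $n$. Using $\DD$, we
view $\bD$ as a functor defined on $F$-gauges.

We first define a Hochschild realization. Let $A$ be a smooth $k$-algebra. For $S\in\QRSP_A$, the ring
$\HH(S/k)$ is even with homotopy ring $\cA(S)/(\sigma,t)$. The functor
\[N\mapsto\tau_{[0,2n-2]}\bigl(N\otimes_{\TC^-(S)}\HH(S/k)\bigr)\]
on $\Proj(\TC^-(S))$ takes values in $\D(k)_{[0,2n-2]}$, whose mapping spaces are $(2n-2)$-truncated.
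It therefore factors through $\Proj_n(\TC^-(S))$, compatibly in $S$. Taking the limit over $S$ defines
\[\rho\colon\cV_n(A)\to\D(k),\]
together with natural maps $\rho(M)\to\rho(M_{A'})$ for $A\to A'$. We use three properties of $\rho$.
\begin{enumerate}
\item[(i)] The functor $\rho\circ\bD$ takes short exact sequences of vector bundles to cofiber
sequences. Indeed, such a sequence is a commutative square with one corner zero, and $\bD(0)=0$. For
each $S$, the resulting sequence of homotopy groups is split exact.
\item[(ii)] Over $A=k$, we have $\rho(\bD M_\Lambda)\simeq\Lambda\otimes\omega$, concentrated in degree
$0$. This holds because $M_\Lambda$ has weights in $[-1,0]$ and $\HH(k/k)=k$.
\item[(iii)] There is an equivalence
\[\rho(\bD\cO\{1\})\simeq(\tau_{[1,n]}\HH(A/k))[-2],\]
natural in $A$. To see this, identify the module underlying $\bD\cO\{1\}$ over $k$ with
$\TC^-(k)[-2]$. By naturality of $\bD$, this fixes such an identification over every $A$. Then use that
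the double-speed Whitehead tower of $\HH(S/k)$ unfolds to the HKR filtration~\cite[Sec.~5]{bms}, which
for smooth $A$ is the Whitehead tower of $\HH(A/k)$.
\end{enumerate}

Now let $\mathrm{Spec}\,A\to X_\Lambda$ be a map from a smooth affine scheme. Pull~\eqref{eq:ext} back
to $A$ and apply $\rho\circ\bD$. By (i), we obtain a boundary map. Precomposing it with base change
from $k$ and using (ii) and (iii), we obtain
\[\Lambda\otimes\omega\to\rho(\bD f^*M_\Lambda)\to\rho(\bD\cO\{1\})[1]
\simeq(\tau_{[1,n]}\HH(A/k))[-1].\]
This map is natural in $\Lambda$ and in $\mathrm{Spec}\,A\to X_\Lambda$.

Its composite with the projection to $\pi_1\HH(A/k)=\Omega^1_{A/k}$ depends only on $\gr\circ\bD=\DD$.
Namely, it is obtained from the map $M_\Lambda[-1]\to\cH_\Lambda\{1\}$ classifying~\eqref{eq:ext} by
reducing modulo $(\sigma,t)$ and taking degree $0$. By Construction~\ref{const:ext}, it is thus, up to
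a unit in $k$, the restriction map
\[\Lambda\otimes\omega=\H^0(X_\Lambda,\Omega^1)\to\Omega^1_{A/k}.\]

The functor $\tau_{[1,n]}\HH(-/k)$ is a Zariski sheaf on smooth affine $k$-schemes, since it is a finite
extension of the sheaves $\Omega^j[j]$. Taking the limit over all $\mathrm{Spec}\,A\to X_\Lambda$ gives
a map from $(\Lambda\otimes\omega)[1]$ to its global sections on $X_\Lambda$. Pass to the stalk at the
origin, and then apply the map
\[\HH(\cO_{X_\Lambda,0}/k)\to\HH(\cO_{X_\Lambda,0}/k)\otimes_{\cO_{X_\Lambda,0}}k\simeq\Omega_\Lambda.\]
The result is a natural transformation $(\Lambda\otimes\omega)[1]\to\tau_{[1,n]}\Omega_\Lambda$. On
$\pi_1$, it evaluates invariant differentials at the origin, up to a unit, and so it is an
isomorphism. This contradicts Lemma~\ref{lem:log}.
\end{proof}

Propositions~\ref{prop:order} and~\ref{prop:mixed} and Theorem~\ref{thm:nogo} together prove
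Theorem~\ref{thm:C}.

\begin{remark}
The proof of Theorem~\ref{thm:nogo} uses neither the circle action nor the Frobenius on the deformed
objects. It sees only their underlying filtered $\THH$-modules, after base change to Hochschild
homology. So the conclusion would not change if one weakened the cyclotomic structure required of a
deformation.
\end{remark}

\end{document}
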